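\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newenvironment{proof}{\par\medskip\noindent{\em Proof:}}{\hfill$\Box$\par\medskip}
\newcommand{\Remark}{\par\medskip\noindent{\em Remark.} }
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}}

\title{Non-selfadjoint perturbations of the Laplacian on the 2-sphere.\\ General complex averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
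\maketitle

\begin{abstract}
We study the individual large eigenvalues of $-\Delta+V$ on the 2-sphere for almost every complex polynomial $V$. No relation is assumed between the real and imaginary parts of the flow average of $V$. Away from a countable set of spectral values, all eigenvalues in a cluster are given modulo $\OO(h^\infty)$ by Bohr--Sommerfeld conditions along cycles in the complex level curves of the average, and the countable set carries no mass in the limit. This follows from a complete asymptotic formula for the characteristic determinant, as a finite sum of exponentials of action integrals with constant coefficients. The formula holds for Berezin--Toeplitz operators on the sphere whose symbols are polynomials of any degree, non-degenerate at infinity.
\end{abstract}

\section{Introduction}

This paper concerns the individual eigenvalues of a non-selfadjoint perturbation of an operator with periodic classical flow, when the averaged perturbation is far from normal. The basic example is $-\Delta+V$ on $S^2$, with $V$ complex. For large $k$ it has $N=2k+1$ eigenvalues of the form $k(k+1)+z$ with $z$ bounded. The numbers $z$ are the eigenvalues of a matrix which quantizes, with Planck's constant $h=2/N$, the average $\langle V\rangle$ of $V$ over great circles. For real $V$ they are distributed like the values of $\langle V\rangle$, by Weinstein's theorem \cite{We}; see also \cite{Gu}. For complex $V$ this can fail completely: all $z$ vanish when $V=(x_1+ix_2)^2$, see \cite{GuUr}.

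Building on the work of Melin and Sj\"ostrand \cite{MeSj1,MeSj2}, Hitrik and Sj\"ostrand \cite{HiSj1,HiSj2,HiSj3} obtained complete eigenvalue asymptotics for analytic perturbations of operators with periodic flow in dimension 2. They require that the real and imaginary parts of the first non-vanishing average be functionally dependent on each energy surface, so that the reduced operator is normal to leading order. Later results on the reduced problem keep a restriction of this kind. Rouby \cite{Ro} and Deleporte and Le Floch \cite{DeLF} treat symbols with a small imaginary part, and Reguer \cite{Re} treats a neighborhood of an elliptic critical value. A general complex symbol has a pseudospectrum with interior points \cite{BoUr}, and there is no real trajectory to deform.

Far from the normal case, the precise results known to us concern second order equations, where the complex WKB method is available. Shapiro, Takemura and Tater \cite{STT} found the limiting spectral curves for the Heun equation. Shapiro \cite{Sh1} treated a class of discrete Schr\"odinger operators with complex potential, and showed that for banded matrices with slowly varying entries the eigenvalue distributions need not converge without a genericity assumption. For higher order equations, concentration on curves is posed as a conjecture or a problem in \cite{Sh1,Sh2}. The reduced operators below are differential operators of arbitrary order, with lower order corrections whose order is unbounded.

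We now describe these operators. Let $\HH_N$ be the irreducible representation of ${\rm SU}(2)$ of dimension $N$, with spin matrices $L_j$. Put $h=2/N$ and $X_j=hL_j$, so that $\|X_j\|\le1$ and
\begin{equation}\label{rel}
[X_1,X_2]=ihX_3\ \hbox{ and cyclically},\qquad X\cdot X=1-h^2/4 .
\end{equation}
For a polynomial $a$ on $\C^3$, we define $\Op(a)$ by substituting $X$ for $x$ and averaging over all orderings. The complex phase space is the quadric $\X=\{x\in\C^3;\ x\cdot x=1\}$. It has the Poisson bracket $\{x_1,x_2\}=x_3$ and the symplectic form $\sigma$ with $\{a,b\}\sigma=da\wedge db$, $\int_{S^2}\sigma=4\pi$. Polynomials on $\X$ are identified with their harmonic representatives on $\C^3$.

We have ${\rm End}\,\HH_N=\bigoplus_{\ell<N}\E_\ell$, where $\E_\ell$ is the image under $\Op$ of the spherical harmonics of degree $\ell$. If $A=\sum A_\ell$ is the corresponding decomposition and $\|A\|_2^2=N^{-1}\tr A^*A$, we set
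$$
|A|_R=\sum_\ell(2\ell+1)R^\ell\|A_\ell\|_2,\qquad R\ge1 .
$$
We consider $P=P_N\in{\rm End}\,\HH_N$ such that, for some polynomials $p=p_0,p_1,\dots$,
\begin{equation}\label{P}
\Big|P-\sum_{j<\nu}h^j\Op(p_j)\Big|_R=\OO(h^\nu)\quad\hbox{for all }\nu\hbox{ and }R .
\end{equation}
This includes every non-commutative polynomial in the $X_j$, and Berezin--Toeplitz operators with polynomial symbols. Let $d\ge1$ be the degree of $p$, and $x_\pm=x_1\pm ix_2$. Substituting $(x_+,x_-,x_3)=(\omega_1^2,-\omega_2^2,\omega_1\omega_2)$ in the part of $p$ of degree $d$ gives a binary form $p^\sharp$ of degree $2d$. We assume that
\begin{equation}\label{nd}
p^\sharp\hbox{ has no multiple factor.}
\end{equation}

The invariant bilinear form on $\HH_N$ defines a transposition, with $X_j^t=-X_j$. Thus $\Op(a)^t=\Op(a\circ\iota)$, where $\iota(x)=-x$. Schr\"odinger operators lead to symmetric matrices, and we treat two cases in parallel.
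\begin{itemize}
\item[(G)] There is no further assumption, and $\PP_d$ is the space of polynomials on $\X$ of degree $\le d$.
\item[(S)] $P^t=P$, all $p_j$ are even, $N$ has a fixed parity, and $\PP_d$ is the space of even polynomials on $\X$ of degree $\le d$.
\end{itemize}
We call $f\in\PP_d$ {\em regular} if it satisfies (\ref{nd}) and $0$ is a regular value of $f$ on $\X$. For a cycle $\gamma$ in $\Sigma_f=\{x\in\X;\ f(x)=0\}$, the action $I_\gamma(f)\in\C/4\pi\Z$ is the integral of $\sigma$ over a chain in $\X$ with boundary $\gamma$.

Our first main result, Theorem \ref{det}, holds near every regular value of $p$. Up to a non-vanishing factor and a relative error $\OO(h^\infty)$, it expresses $\det(P-z)$ as a finite sum
$$
\sum_\gamma a_\gamma e^{-iJ_\gamma(z;h)/h},\qquad J_\gamma(z;h)=I_\gamma(p-z)+\OO(h),
$$
where the $J_\gamma$ are the full WKB actions and the $a_\gamma$ are constants. The second, Theorem \ref{BS}, concerns almost every $p$. Away from a countable set, all eigenvalues are given modulo $\OO(h^\infty)$ by conditions $J_\gamma(z;h)\in2\pi h(\Z+\theta)$, and the eigenvalue distribution converges to a measure carried by arcs on which an action is real. Theorem \ref{sphere} gives the same conclusions for $-\Delta+V$, for almost every complex polynomial $V$. We do not give a rule for finding the cycles that occur or the constants $a_\gamma$, $\theta$. Nor do we treat perturbations so strong that the clusters overlap, which are allowed in \cite{HiSj1,HiSj2}.

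The proof uses no Stokes geometry. We regard the determinant as a function of the symbol, and show that it is essentially a function of the exponentiated actions alone, independent even of $N$. A growth estimate then forces this function to be a Laurent polynomial. Several ideas are borrowed. The full actions are those of Voros \cite{Vo}, and Laurent polynomials in their exponentials are predicted for traces of monodromy in \cite{GMN}. The reduction to finitely many parameters is a quantitative form of versal deformation, compare \cite{CdV}. The passage from periodicity to convexity with integer slopes resembles Avila's quantization of the acceleration \cite{Av}, and scaling limits of subharmonic functions are used as in \cite{Az}.

The sections are arranged in the following way.

\noindent Section 2 sets up the calculus and the action integrals.

\noindent Section 3 reduces small perturbations to a finite dimensional family, with an error of any prescribed exponential size.

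\noindent Section 4 compares determinants by means of Grushin problems.

\noindent Section 5 derives the asymptotic formula for the determinant.

\noindent Section 6 deduces the Bohr--Sommerfeld conditions.

\noindent Section 7 applies them to complex potentials on $S^2$, with a remark on vanishing averages.

\section{Symbolic calculus and action integrals}

If $(T_i)$ is an orthonormal basis of $\E_\ell$, then $\sum T_i^*T_i$ is scalar by Schur's lemma. Hence $\|A\|\le(2\ell+1)^{1/2}\|A\|_2$ on $\E_\ell$. For $\ell\le\ell'$, a product of elements of $\E_\ell$ and $\E_{\ell'}$ has at most $2\ell+1$ components, all of degree $\le\ell+\ell'$. It follows that
\begin{equation}\label{alg}
\|A\|\le|A|_R,\qquad|AB|_R\le2|A|_R|B|_R .
\end{equation}
In particular a word of length $m$ in the $X_j$ has norm $\le(6R)^m$. Let $B_\rho\subset\C^3$ be the ball of radius $\rho\ge100R$. By Taylor expansion, $\Op(a)$ is then defined for $a$ holomorphic in $B_\rho$. A {\em symbol} is a formal series $a=\sum h^ja_j$ of such functions, and $A\sim\Op(a)$ means that $A$ has the corresponding asymptotic expansion in the norm $|\cdot|_R$.

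Exchanging two adjacent letters in a word produces $h$ times a shorter word. For monomials $a,b$ of total degree $m$, repeated reordering expands $\Op(a)\Op(b)$ to order $\nu$, with a remainder $\OO_\nu(h^\nu m^{2\nu}(6R)^m)$. Summing Taylor series, we get for all symbols
\begin{equation}\label{star}
\Op(a)\Op(b)\sim\Op(a\star b),\qquad a\star b=ab+\frac{ih}2\{a,b\}+\dots
\end{equation}
The terms of $\star$ are bidifferential operators \cite{Gutt}. The symbol $x\cdot x-1+h^2/4$ is central and has quantization $0$, and we compute modulo the ideal that it generates. A function vanishing on $\X$ is then equivalent to a symbol which is $\OO(h^2)$.

Holomorphic functions on closed submanifolds of a Stein manifold will be extended, and divided by defining functions, by Cartan's theorem B. Together with (\ref{alg}) and a Neumann series, this shows the following. If the leading term of a matrix symbol $a$ is invertible along $\X\cap B_\rho$ and $A\sim\Op(a)$, then $A$ is invertible for small $h$, and $A^{-1}$ also has a symbol. Moreover, $h\tr\Op(a)$ has a complete expansion
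\begin{equation}\label{trace}
h\tr\Op(a)\sim\frac1{2\pi}\int_{S^2}a_0\,\sigma+\dots
\end{equation}
Indeed, we may average $a$ over ${\rm SO}(3)$. Then $a_0$ is constant on $\X$, and we subtract that constant and iterate.

Fix a regular $f_0\in\PP_d$. The closure of $\Sigma_{f_0}$ in the projective quadric is a smooth curve of bidegree $(d,d)$. It is connected, has genus $(d-1)^2$, and has $2d$ points at infinity. On $\Sigma_f$, let $dt$ be the holomorphic 1-form dual to the Hamilton field $\{f,\cdot\}$. The differential of the action is
\begin{equation}\label{dI}
dI_\gamma(f)\,q=-\oint_\gamma q\,dt .
\end{equation}
In case (G), let $\Gamma=H_1(\Sigma_{f_0};\Z)$. In case (S), let $\Gamma$ be the quotient of this group by its $\iota$-invariant classes. Since $\iota$ reverses $\sigma$ and $dt$, an invariant class satisfies
\begin{equation}\label{inv}
I_\gamma\in2\pi\Z,\qquad\oint_\gamma q\,dt=0\ \hbox{ for even }q .
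\end{equation}
In both cases $\Gamma$ is a lattice. We choose loops $\gamma_1,\dots,\gamma_b$ which form a basis of it, and local branches $I_1,\dots,I_b$ of their actions.

We shall let $f$ vary in $\PP_{d_1}$, for a large fixed $d_1\ge2d$, in a neighborhood $\Omega=\Omega_0\times\Omega_1$ of $f_0$. Here $\Omega_0\subset\PP_d$ is a small ball around $f_0$, fixed once and for all, and $\Omega_1$ is a small ball around $0$ in the harmonics of degree $>d$. We take $\rho$ large and then $\Omega_1$ small. By (\ref{nd}), the curves $\Sigma_f$, $f\in\Omega$, are then smooth in $\overline B_\rho$ and transversal to its boundary. They form a trivial fibration there, with fibers diffeomorphic to $\Sigma_{f_0}$. From now on $\Sigma_f$ denotes the part inside $B_\rho$.

\begin{prop}\label{per}
{\rm (a)} If $d_1$ is large, $I=(I_1,\dots,I_b):\PP_{d_1}\to\C^b$ is a submersion at $f_0$.

\noindent{\rm (b)} The map $\Im I:\PP_d\to\R^b$ is a submersion at $f_0$.

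\noindent{\rm (c)} Let $q$ be holomorphic on $\Omega\times B_\rho$, even in case {\rm (S)}, with $\oint_{\gamma_j}q\,dt=0$ for all $j$ and $f$. Then $q=\{f,g\}+f\chi$ on $\X$, with $g,\chi$ holomorphic on $\Omega\times B_\rho$. In case {\rm (S)} we can take $g$ odd and $\chi$ even.
\end{prop}

\begin{proof}
(a) By the Behnke--Stein theorem, every class in $H^1(\Sigma_{f_0};\C)$ is represented by a holomorphic form $q\,dt$. We extend $q$ to the ball and approximate it by polynomials. In case (S) we take the even part.

(b) The form $q\,dt$ is the residue of $q\sigma/f_0$, and $\sigma$ has a double pole at infinity. For $\deg q<d$, it therefore has at most simple poles at infinity. There are $d^2=(d-1)^2+2d-1$ independent such $q$, so we obtain all forms with at most simple poles there. A real homology class which annihilates all of them vanishes. Indeed, the holomorphic forms and their conjugates show that it is a combination of loops around the punctures, and the residues are arbitrary with sum zero. If $\Im I$ is not a submersion, then by complex linearity some nonzero $\gamma\in\Gamma\otimes\R$ annihilates $q\,dt$ for all $q\in\PP_d$. We get a contradiction by applying the preceding observation to $\gamma$ in case (G), and to $\gamma-\iota\gamma$ in case (S).

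(c) All periods of $q\,dt$ vanish, by (\ref{inv}). Let $g$ extend its primitive, and divide $q-\{f,g\}$ by $f$. In case (S), replace $g$ and $\chi$ by their odd and even parts, respectively.
\end{proof}

To define the full actions, we realize $\HH_N$ as the polynomials in $w$ of degree $<N$, with
\begin{equation}\label{chart}
X_-=h\partial_w,\qquad X_3=hw\partial_w-1+h/2,\qquad X_+=(2-h)w-hw^2\partial_w .
\end{equation}
The formulas $(x_-,x_3,x_+)=(\xi,w\xi-1,2w-w^2\xi)$ give coordinates on the complement of a line in $\X$, in which $\sigma=i\,d\xi\wedge dw$. We let the loops $\gamma_j$ avoid the finitely many points where $w$ is not a local coordinate on $\Sigma_f$. Along $\gamma_j$ put $\varphi=\int\xi\,dw$, and consider formal expressions
$$
u=e^{\varphi/h}(u_0+hu_1+\dots).
$$
For a polynomial $a$, each coefficient of $e^{-\varphi/h}\Op(a)e^{\varphi/h}$, as a series in $h$, is a differential operator depending only on a finite jet of $a$ along the curve. Hence all symbols act on these expressions, compatibly with $\star$ and (\ref{rel}).

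Let $a=f+ha_1+\dots$ Then $\Op(a)u=0$ is a sequence of transport equations. The first is
\begin{equation}\label{transp}
du_0/u_0=\vartheta_f+ia_1\,dt,
\end{equation}
where $\vartheta_f$ depends only on $f$. The solution is unique up to a factor in $\C[[h]]$. Continuation around $\gamma_j$ multiplies it by a {\em multiplier}
$$
e^{-iJ_j(a;h)/h},\qquad J_j(a;h)=I_j(f)+\OO(h).
$$
This defines the formal series $J_j$, whose terms depend holomorphically on parameters. We define $J_\gamma$ for $\gamma\in\Gamma$ by linearity, and use the same notation for asymptotic sums. The multipliers do not change when $a$ is multiplied on either side by an elliptic symbol. By the transport equations,
\begin{equation}\label{varJ}
J_j(a+h^\nu q;h)=J_j(a;h)-h^\nu\oint_{\gamma_j}q\,dt+\OO(h^{\nu+1}),\qquad\nu\ge1 .
\end{equation}

\section{Reduction to a finite dimensional family}

Put $D_N(f)=\det\Op(f)$. The resolvent of $\Op(f)$ may be exponentially large, so a remainder $\OO(h^\infty)$ in the operator cannot be neglected in $D_N$. We shall absorb it into $f$ instead.

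\begin{prop}\label{versal}
Given $K>0$, let $R$ be large enough and then $\Omega_1$ small enough. Let $\nu\ge2$ and $|B|_R=\OO(h^\nu)$, with $B^t=B$ in case {\rm (S)}. Then, uniformly for $f\in\Omega$, there is $\widetilde f=f+\OO(h^\nu)$ in $\PP_{d_1}$ such that
$$
\det(\Op(f)+B)=e^{\OO(h^{\nu-1})}D_N(\widetilde f)+\OO(e^{-K/h}).
$$
\end{prop}

\begin{proof}
Write $A=\Op(f)$ and $\mathcal L(F,G)=AF+FA+\frac ih[A,G]$. First let $f\in\Omega_0$ and $Y\in\E_\ell$, with $d_1<\ell\le N/2$. We claim that there are $F\in\E_{\ell-d}$ and $G\in\E_{\ell-d+1}$, linear in $Y$, such that
\begin{equation}\label{top}
\|F\|_2+\ell\|G\|_2\le C\|Y\|_2,\qquad\mathcal L(F,G)-Y\in\bigoplus_{\ell-2d\le j<\ell}\E_j ,
\end{equation}
with $C$ independent of $\ell$ and $N$.

Identify $\E_\ell$ with the binary forms of degree $2\ell$, by $\Op(a)\mapsto a^\sharp$. By (\ref{rel}), the top component of a product is the product of the forms. That of $h^{-1}$ times a commutator is a fixed nonzero multiple of their Jacobian. Give the forms of degree $m$ the ${\rm SU}(2)$-invariant Hilbert norm with $\|\omega_1^m\|=1$. Multiplication by $\omega_i$ then has norm $\le1$, and $\partial_i$ has norm $\le m$. By Schur's lemma, $\|\cdot\|_2$ on $\E_\ell$ is this norm times $\|X_+^\ell\|_2$. Summation of the matrix elements gives
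$$
\|X_+^\ell\|_2^2=\frac{h^{2\ell}(\ell!)^2}N\binom{N+\ell}{2\ell+1}=\prod_{j=1}^\ell\frac{2j}{2j+1}\Big(1-\frac{j^2}{N^2}\Big).
$$
All factors lie in $[1/2,1]$ when $\ell\le N/2$. It is therefore enough to solve the problem for forms.

Let $q$ be a form of degree $2\ell$. By (\ref{nd}), every monomial of degree $4d$ lies in the ideal of $\partial_1f^\sharp$ and $\partial_2f^\sharp$. Applying Euler's identity $4d$ times to $q$, we get $q=q_1\partial_1f^\sharp+q_2\partial_2f^\sharp$ with $\|q_i\|\le C\|q\|$. Put
$$
m=2\ell-2d+2,\qquad g=\frac{\omega_2q_1-\omega_1q_2}m,\qquad\chi=\frac{\partial_1q_1+\partial_2q_2}m .
$$
Then $q_1=\partial_2g+\omega_1\chi$ and $q_2=-\partial_1g+\omega_2\chi$. Hence
$$
q=\partial_1f^\sharp\,\partial_2g-\partial_2f^\sharp\,\partial_1g+2d\,f^\sharp\chi,\qquad\|\chi\|+\ell\|g\|\le C\|q\|,
$$
which proves (\ref{top}).

The operator $h^{-1}[X_j,\cdot\,]$ has norm $\le\ell$ on $\E_\ell$. Thus the error $\mathcal L(F,G)-Y$ is $\OO(\|Y\|_2)$ in $\|\cdot\|_2$. As it has lower degree, its norm $|\cdot|_R$ is $\le CR^{-1}|Y|_R$. If we add $f_1\in\Omega_1$ to $f$, keeping $F$ and $G$, the error changes by at most $C_R|f_1||Y|_R$. We take $R$ large and then $\Omega_1$ small, and sum a Neumann series. For every matrix $Y$ we obtain, linearly in $Y$,
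\begin{equation}\label{lin}
Y=\mathcal L(F,G)+T,\qquad|F|_R+|G|_R+h^{-1}|[A,G]|_R+|T|_R\le C_R|Y|_R ,
\end{equation}
where $T$ has components only in the degrees $\le d_1$ and $>N/2$. In case (S), if $Y$ is symmetric, then $F$ and $T$ are symmetric and $G$ is antisymmetric.

Let $|B|_R\le C_1h^\nu$ and $|Y|_R\le4C_1h^\nu$. By (\ref{alg}) and (\ref{lin}),
$$
(1-F)e^{iG/h}(A+B)e^{-iG/h}(1-F)=A+T+\big(B-Y+\mathcal N(Y)\big),
$$
where $\mathcal N$ is holomorphic and $|\mathcal N(Y)|_R=\OO(h^{2\nu-1})$. By the Cauchy inequalities, $Y\mapsto B+\mathcal N(Y)$ is a contraction of the ball $|Y|_R\le2C_1h^\nu$. It preserves symmetry in case (S). At its fixed point,
$$
\det(A+B)=\det(1-F)^{-2}\det(A+T)=e^{\OO(h^{\nu-1})}\det\big(\Op(\widetilde f)+T'\big).
$$
Here $\widetilde f=f+\OO(h^\nu)$, and $T'$ is the part of $T$ of degree $>N/2$, so $\|T'\|\le R^{-N/2}$. Removing $T'$ changes the determinant by at most $NC_0^NR^{-N/2}$, where $C_0$ bounds $1+\|\Op(\widetilde f)\|$ and is independent of $R$. This is $\OO(e^{-K/h})$ for large $R$.
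\end{proof}

\section{Grushin problems and comparison of determinants}

Fix $K$, and choose $R$, $\rho$ and $\Omega_1$ accordingly. We write
$$
D(f)\doteq e^{\kappa(f;h)}D_N(f')
$$
if, for every $\nu$, equality holds after adding $\OO(h^\nu)$ to $\kappa$ and to $f'$, and $\OO(e^{-K/h})$ to the right hand side. These errors are uniform for $f$ in compact subsets of $\Omega$, but need not be holomorphic. The letter $\kappa$ denotes a formal series $\kappa_0+h\kappa_1+\dots$ with holomorphic terms. Arbitrarily small reductions of $\Omega$ and $\rho$ will be made without comment.

\begin{prop}\label{compare}
Let $s\in\{0,1\}$ in case {\rm (G)} and $s\in\{0,2\}$ in case {\rm (S)}, and put $h'=2/(N+s)$. On $\HH_{N+s}$ consider $A(f)=\Op(f)$. If $s=0$ we also allow $A(f)=\Op(f)+P-\Op(p)$. Let $a=f+ha_1+\dots$ be the symbol of $A(f)$. Let $f'=f+hv_1(f)+\dots$ be a formal series with $v_j:\Omega\to\PP_{d_1}$ holomorphic, and assume that
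\begin{equation}\label{same}
e^{-iJ_j(a;h')/h'}=e^{-iJ_j(f';h)/h},\qquad1\le j\le b,
\end{equation}
as formal expansions. Then $\det A(f)\doteq e^{\kappa(f;h)}D_N(f')$ for some $\kappa$.

If $s=0$, $a=f$, and $v_1$ ranges over a finite dimensional complex vector space on which $\oint_{\gamma_j}v_1\,dt=0$ for all $j$, then $\kappa_0$ can be chosen linear in $v_1$.
\end{prop}

\begin{proof}
We first write $A(f)$ as a matrix of operators on $\HH_N$. Let $L'$ be the spin matrices of $\HH_{s+1}$, and let $e$ be the invariant projection of $\HH_N\otimes\HH_{s+1}$ onto its component $\HH_{N+s}$. On the component $\HH_{N+2j}$, the operator $L'\cdot X$ equals $j$ plus a constant times $h$. Thus $e$ is a polynomial in $L'\cdot X$ with coefficients analytic in $h$. Its leading symbol $e_0(x)$, $x\in\X$, is the rank one spectral projection of $L'\cdot x$ for the eigenvalue $s/2$. For $s>0$ put
$$
\mathcal A=1-e+e\,f(X'),\qquad X'=h'(L+L'),
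$$
with symmetric ordering in $f(X')$, which commutes with $e$. For $s=0$ put $\mathcal A=A(f)$ and $e_0=1$. In both cases $\det\mathcal A=\det A(f)$. The leading symbol of $\mathcal A$ is ${\bf a}=1+(f-1)e_0$. Its determinant is $f$, and its adjugate equals $e_0$ on $\Sigma_f$.

Realize $\HH_{s+1}$ as the polynomials of degree $\le s$ in $w'$. A direct calculation with (\ref{chart}) shows that the range of $e_0$ is spanned by $(1+\xi(w'-w)/2)^s$, and that its kernel consists of the polynomials vanishing at $w'=w$. Along $\Sigma_f$, define a non-vanishing section $\psi$ of the range of $e_0$, holomorphic in $f$, by the differential equation
\begin{equation}\label{psi}
e_0\,d\psi=i(a_1-v_1)\,\psi\,dt .
\end{equation}
Its value $\psi(w)$ at $w'=w$ satisfies
\begin{equation}\label{psiw}
d\log\psi(w)=\frac s2\,\xi\,dw+i(a_1-v_1)\,dt .
\end{equation}
Since $1/h'=1/h+s/2$, comparison with (\ref{transp}) shows that $\psi(w)$ is the quotient of the leading terms of the WKB solutions for $(a,h')$ and $(f',h)$. By (\ref{same}), and by (\ref{inv}) in case (S), $\psi$ is single valued.

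Let $\psi'$ be the row vector with $e_0=\psi\psi'$. Choose a holomorphic column $r_-$ and a holomorphic row $r_+$ on $\Omega\times B_\rho$ which restrict to $-\psi$ and $\psi'$ on $\Sigma_f$. The function $1+r_+\,{\rm adj}({\bf a})\,r_-$ vanishes on $\Sigma_f$, so it equals $fr_0$ on $\X$, with $r_0$ holomorphic. We pose the Grushin problem
$$
\mathcal M=\begin{pmatrix}\mathcal A&\Op(r_-)\\ \Op(r_+)&\Op(r_0)\end{pmatrix},\qquad
\mathcal M^{-1}=\begin{pmatrix}E&E_+\\E_-&E_{-+}\end{pmatrix}.
$$
The leading symbol ${\bf m}$ of $\mathcal M$ has determinant $1$ on $\X$, so the inverse exists and has a symbol. The leading symbol of $E_{-+}$ is $f$, and that of $E_+$ equals $\psi$ on $\Sigma_f$. Moreover,
$$
\det\mathcal A=\det\mathcal M\,\det E_{-+}.
$$

In case (S) we can keep the symmetry. We have $e_0(-x)^t=e_0(x)$, so $\psi(-x)^t$ is a nonzero multiple of $\psi'(x)$. The factor is $\psi(-x)^t\psi(x)$. It is constant on $\Sigma_f$ by (\ref{psi}), since $\iota$ reverses $(a_1-v_1)dt$, and we normalize it to be $-1$. We may then take $r_+(x)=r_-(-x)^t$ and $r_0$ even, which makes $\mathcal M$ and $E_{-+}$ symmetric.

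Next we compute $\det\mathcal M$. The Stein manifold $\Omega\times(\X\cap B_\rho)$ has the homotopy type of $S^2$, and $\pi_2({\rm SL}_{s+2}(\C))=0$. By the Oka--Grauert principle \cite{Gr}, ${\bf m}$ is homotopic to $1$ through holomorphic maps into ${\rm SL}_{s+2}(\C)$. On a slightly smaller domain it is therefore a finite product $\prod e^{y_j}$, with $y_j$ holomorphic and traceless. Join $1$ to $\mathcal M$ by operators $\mathcal M_\tau$ with leading symbols $\prod e^{\tau y_j}$, interpolating the remainder linearly. By (\ref{trace}),
$$
\partial_\tau\log\det\mathcal M_\tau=\tr\mathcal M_\tau^{-1}\partial_\tau\mathcal M_\tau
$$
has a complete expansion with no term in $h^{-1}$. Hence $\det\mathcal M=e^{\kappa+\OO(h^\infty)}$ for some $\kappa$.

Let $u$ be a WKB solution of $E_{-+}u=0$. Then $\mathcal AE_+u=0$, and for $s>0$ this gives $f(X')E_+u=0$. Restriction to $w'=w$ intertwines $X'$ with the operators (\ref{chart}) for $N+s$. Thus $(E_+u)|_{w'=w}$ is a WKB solution for $(a,h')$, with leading term $e^{\varphi/h}\psi(w)u_0$. This has two consequences. By (\ref{same}), $E_{-+}$ has the same multipliers as $f'$. By (\ref{psiw}) and (\ref{transp}), the term of order $h$ in its symbol equals $v_1$ on $\Sigma_f$.

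Suppose now that an operator with leading symbol $f$ has the same multipliers as $f'$, and that its symbol is $f'+h^\nu q+\dots$, with $\nu\ge1$. For $\nu\ge2$ the periods of $q\,dt$ vanish by (\ref{varJ}). For $E_{-+}$ and $\nu=1$ they vanish by what we have just proved. Write $q=\{f,g\}+f\chi$ by Proposition \ref{per}. Multiply the operator on the left and on the right, respectively, by
$$
\Op\big(e^{-ih^{\nu-1}g-h^\nu\chi/2}\big)\quad\hbox{and}\quad\Op\big(e^{ih^{\nu-1}g-h^\nu\chi/2}\big).
$$
By (\ref{star}) the new symbol is $f'+\OO(h^{\nu+1})$. The multipliers are preserved, and so is the symmetry in case (S). The product of the two factors has symbol $1-h^\nu\chi+\dots$ The logarithm of its determinant thus has a complete expansion, beginning with $-h^{\nu-1}(2\pi)^{-1}\int_{S^2}\chi\sigma$. After any finite number of such steps we apply Proposition \ref{versal}, and the first assertion follows.

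Under the assumptions of the second assertion no Grushin problem is needed. We start directly with $\Op(f)$, $\nu=1$ and $q=-v_1$, and choose $g$ and $\chi$ linear in $v_1$.
\end{proof}

\section{Asymptotics of the determinant}

Let $n=\dim\PP_{d_1}$. By Proposition \ref{per}(a), the functions $c_j=J_j(f;h)$, $j\le b$, can be completed by linear functions to a system of coordinates $c=(c_1,\dots,c_n)$ on $\Omega$, for all small $h\ge0$. We regard $D_N$ as a function of $c$. From now on $s=1$ in case (G) and $s=2$ in case (S). Proposition \ref{compare} gives
\begin{align}
D_N(c)&\doteq e^{\kappa_v(c;h)}D_N(c+hv),\qquad v\in2\pi\Z^b\times\C^{n-b},\label{e1}\\
D_{N+s}(c)&\doteq e^{\kappa_*(c;h)}D_N((1+s/N)c).\label{e2}
\end{align}

The functions $h\log|D_N|$ are plurisubharmonic and locally uniformly bounded above. Since $\pm D_N(f_0-z)$ is monic of degree $N$ in $z$, its maximal modulus on $|z|\le r$ is at least $r^N$. We use the compactness theorem and Hartogs' lemma \cite[Theorem 4.1.9]{Ho}. Every subsequence of $h\log|D_N|$ has a further subsequence converging in $L^1_{\rm loc}$ to a plurisubharmonic function $U$, and
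\begin{equation}\label{low}
\sup_{|z|\le r}U(f_0-z)\ge2\log r .
\end{equation}
We call such $U$ a {\em limit}. The analysis takes five steps.

\step{1. Removal of the factors $e^\kappa$.}
We claim that for large $K$, the factor $e^\kappa$ is unique in any relation $D(c)\doteq e^\kappa D_N(\widetilde c)$, where $\widetilde c=c+\OO(h)$ is a given affine function of $c$.

Take a limit $U$. By (\ref{low}) and the mean value inequality, $U>1-K$ on a subset of $\Omega$ of positive measure. Let $c_*$ be a point of this set and let $r>0$ be small. Along the subsequence, $\log\sup_{B(c_*,r')}|D_N|$ varies by $\OO(1/h)$ for $r'\in[r/2,r]$. Hence for some $r'$ it increases by less than $1$ between $r'$ and $r'+h^2$. At a maximum point $c_N$ of $|D_N|$ in $\overline B(c_*,r')$ we have $|D_N(c_N)|\ge e^{(1-K)/h}$, and the Cauchy inequalities give
$$
D_N(c_N+\OO(h^\nu))=(1+\OO(h^{\nu-2}))D_N(c_N).
$$
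If both $\kappa$ and $\kappa'$ occur, then $e^{\kappa-\kappa'}-1=\OO(h^\infty)$ where $\widetilde c=c_N$. A first nonzero term of this formal series would vanish somewhere in $\overline B(c_*,r)$ for every $r$. It would then vanish at $c_*$, and so on a set of positive measure. This proves the claim.

In particular the factors in (\ref{e1}) and (\ref{e2}) do not depend on $K$. Write $\kappa^j=\kappa_{2\pi e_j}$, and let $\Delta_j=e^{2\pi h\partial_j}-1$. Performing two translations in either order gives $\Delta_l\kappa^j=\Delta_j\kappa^l$. Now $\Delta_j=2\pi h\,\partial_jT_j$, where $T_j=1+\OO(h)$ is a formal differential operator with constant coefficients. So the form $\sum_jT_j^{-1}\kappa^j\,dc_j$ is closed, and there is a formal series $S=S_0+hS_1+\dots$ with $\Delta_jS=-h\kappa^j$ for all $j$.

For $e^{-S/h}D_N$, the factor in (\ref{e1}) equals $1$ when $v\in2\pi\Z^n$. For $j>b$ we use the choice of $\kappa^j$ given by the second part of Proposition \ref{compare}. The factor is then $e^{\OO(h)}$ for all $v\in\{0\}\times\C^{n-b}$. Since $(1+s/N)h'=h$, we can also perform (\ref{e2}) and a translation in either order. The new $\kappa_*$ is therefore formally periodic, hence independent of $c$. A formal series in $1/N$ is the increment, from $N$ to $N+s$, of an expression $\beta_0N+\beta\log N+\sum_{j\ge1}\beta_jN^{-j}$. We absorb all of this but the logarithm into $S/h$, and take an asymptotic sum of $S$. The function
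$$
Z_N=N^{-\beta}e^{-S/h}D_N
$$
then satisfies
\begin{align}
Z_N(c)&\doteq Z_N(c+hv),&&v\in2\pi\Z^n,\label{z1}\\
Z_N(c)&\doteq e^{\OO(h)}Z_N(c+hv),&&v\in\{0\}\times\C^{n-b},\label{z2}\\
Z_{N+s}(c)&\doteq Z_N((1+s/N)c).\label{z3}
\end{align}
The additive errors are now $\OO(e^{(\lambda-1)/h})$, where $\lambda=C-K$ and $C$ is independent of $K$.

\step{2. Convexity.}
Put $Z_N^+=\max(|Z_N|,e^{\lambda/h})$. For this function the additive errors are relatively exponentially small, so (\ref{z1}) and (\ref{z2}) can be iterated $\OO(1/h)$ times. Let $U$ be a limit and $W=U-\Re S_0$. Taking suprema over small balls and using Hartogs' lemma, we see that $\max(W,\lambda)$ is locally invariant under real translations of $c$ and under complex translations of $c_{b+1},\dots,c_n$. Being plurisubharmonic, it is locally a convex function of $\Im I$.

By Proposition \ref{per}(b), the functions $\Im I_j$ are part of a system of real coordinates on $\PP_d$ near $f_0$. Recall that $\Omega_0$ does not depend on $K$. Letting $K\to\infty$, we find that $W|_{\PP_d}$ is convex in a fixed coordinate ball around $f_0$. It is bounded above there. By (\ref{low}) it is bounded below at some point of the concentric ball of half the radius. Convexity gives $W(f_0)\ge-C_2$, with $C_2$ independent of the limit.

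We now fix $K$ so that $\lambda<-C_2-1$. Write $y=\Im c$, and let $c^0$, $y^0$ correspond to $f_0$ at $h=0$. The convex functions $\max(W,\lambda)$ are uniformly bounded near $c^0$ in $\C^n$, hence uniformly Lipschitz on a smaller neighborhood. On a fixed neighborhood of $c^0$, every limit $W=W(y)$ is therefore convex, uniformly Lipschitz, and $>\lambda+1/2$. Below, $\Re c$ ranges over a small cube $Q$ centered at $\Re c^0$, and $y$ over a neighborhood of $y^0$ which is reduced finitely many times.

\step{3. Integer slopes.}
In this step we stay on a subsequence with limit $W$. Set
$$
M_N(y)=\sup\{Z_N^+(c);\ \Re c\in Q,\ |\Im c-y|\le h\}.
$$
By (\ref{z1}), a point $c$ can be moved so that $\Re c$ is within $\OO(h)$ of any given point of $Q$. This changes $\Im c$ by $\OO(h^\infty)$, and $Z_N^+$ by a factor at most $2$.

We shall use the following consequence of the maximum principle. Suppose that a subharmonic function in the half disc $|\zeta|<\delta$, $\Im\zeta>0$, is $\le0$ on the diameter and $\le C'$ everywhere, with $C'\ge0$. Then its value at $\zeta=i\tau$ is $\le2C'\tau/\delta$. We apply this on the lines $c+\zeta\eta$, with $\eta$ a real unit vector and $\Re c$ in the middle half of $Q$.

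First, $h\log M_N\to W$ uniformly. The upper bound is Hartogs' lemma. Suppose that $h\log M_N(y_N)\le W(y)-\epsilon$ along a sequence with $y_N\to y$. The half disc estimate gives $h\log Z_N^+\le W(y)-\epsilon+C|\Im c-y_N|$, which contradicts the continuity of $W$.

Next, let $\Phi$ be Lipschitz and positively homogeneous of degree 1, with $W(y+\eta)\le W(y)+\Phi(\eta)$ for $|\eta|\le\delta$. For $|\Im c-y|\le h$, the function
$$
\log Z_N^+(c+\zeta\eta)-\log M_N(y)-\Phi(\eta)\Im\zeta/h
$$
is $\le0$ on the diameter, and $\le o(1/h)$ on the half disc. Therefore
\begin{equation}\label{growth}
M_N(y+\eta)\le CM_N(y)\exp\frac{\Phi(\eta)+o(1)|\eta|}h,\qquad|\eta|\le\delta/2 .
\end{equation}
This is uniform in $y$ as long as $\Phi$ and $\delta$ are fixed.

Let $W$ be differentiable at $y$. Choose $c_N$ with real part near the center of $Q$, $|\Im c_N-y|\le2h$ and $|Z_N(c_N)|\ge M_N(y)/4$. For every $\epsilon>0$ we may use $\Phi(\eta)=\nabla W(y)\cdot\eta+\epsilon|\eta|$ in (\ref{growth}). A subsequence of $Z_N(c_N+h\zeta)/M_N(y)$ thus converges to a nonzero entire function of $\zeta\in\C^n$. It is $2\pi\Z^n$-periodic and $\OO(e^{\Phi(\Im\zeta)})$ for every $\epsilon$. If $e^{-i\gamma\cdot\zeta}$ occurs in its Fourier series, this bound forces $\gamma=\nabla W(y)$.

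So $\nabla W\in\Z^n$ wherever the gradient exists. Consequently $W$ is the maximum of finitely many affine functions. Their slopes belong to a finite subset $\Lambda_0$ of $\Z^b\times\{0\}\simeq\Gamma$, which is independent of the limit.

\step{4. Uniqueness and homogeneity of the limit.}
Let $\epsilon_0>0$ be small. Iterating (\ref{z3}) gives $Z_{N'}(c)\doteq Z_N(N'c/N)$ for $N\le N'\le(1+2\epsilon_0)N$, $N'\equiv N$ mod $s$. If a sequence $N_j$ has the limit $W$ and $N_j'/N_j\to\tau\in[1,1+\epsilon_0]$, it follows that
\begin{equation}\label{scale}
\hbox{the sequence }N_j'\hbox{ has the limit }W(\tau y)/\tau .
\end{equation}

Fix $y$ and put $\alpha_N=h\log M_N(y)$. Suppose that this bounded sequence does not converge. Choose $\alpha'<\alpha$ strictly between its lower and upper limits, with $\alpha$ outside the finite set $\Lambda_0\cdot y$. Take $N_j'\to\infty$ with $\alpha_{N_j'}<\alpha'$, and let $N_j$ be the last index before $N_j'$ with $\alpha_{N_j}\ge\alpha$. Then $N_j\to\infty$. After a diagonal extraction, the sequences of admissible integers nearest to $\tau N_j$ have limits $W_\tau$ for all rational $\tau\in(0,1]$. By (\ref{scale}) they have limits for all $\tau\in(0,1+\epsilon_0]$.

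Put $\phi(\tau)=\tau W_\tau(y)$. By (\ref{scale}), $\phi(\tau')=\tau W_\tau(\tau'y/\tau)$ when $1\le\tau'/\tau\le1+\epsilon_0$. Hence $\phi$ is convex, with one-sided derivatives in $\Lambda_0\cdot y$, and $\phi(\tau)=\OO(\tau)$. Also $\phi(1)=\alpha$, since the sequences $N_j$ and $N_j+s$ have the same limit. Convexity gives $\phi'(1+)\ge\phi(1)-\phi(0+)=\alpha$. The inequality is strict by the choice of $\alpha$, so $W_\tau(y)>\alpha$ for $\tau$ slightly larger than $1$. On the other hand, $N_j'/N_j$ stays away from $1$ by (\ref{scale}), and $\alpha_N<\alpha$ for $N_j<N\le N_j'$. This is a contradiction.

There is thus only one limit $W$, and (\ref{scale}) says that it is homogeneous. Let $\Lambda\subset\Gamma$ be the set of lattice points in the subdifferential of $W$ at $y^0$, which is a lattice polytope. Near $y^0$,
\begin{equation}\label{W}
W(y)=\max_{\gamma\in\Lambda}\gamma\cdot y,\qquad\gamma\cdot y^0=W(y^0)\ \hbox{ for all }\gamma\in\Lambda .
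\end{equation}
We extend $W$ to $\R^n$ by this formula. It is subadditive, so (\ref{growth}) holds with $\Phi=W$, uniformly for $y$ near $y^0$.

\step{5. Fourier expansion.}
For $y$ near $y^0$ and $\gamma\in\Z^n$, let $a_\gamma(y)$ be the mean value of $Z_N(c)e^{i\gamma\cdot c/h}$ over the cell $\Re c^0+iy+[0,2\pi h]^n$. Consider
$$
g(\zeta)=Z_N(\Re c^0+iy+h\zeta)/M_N(y),\qquad|\zeta|\le2L\log(1/h),
$$
where $L$ is arbitrary but fixed. By (\ref{growth}), $|g(\zeta)|\le Ce^{W(\Im\zeta)+o(1)|\Im\zeta|}$. By (\ref{z1}) and the Cauchy inequalities, $g$ and its derivatives are periodic up to $\OO(h^\infty)$. Differentiation under the integral sign therefore gives, for $\gamma\in\Lambda$,
\begin{equation}\label{da}
\partial_ya_\gamma(y)=\OO(h^\infty)M_N(y)e^{-\gamma\cdot y/h}.
\end{equation}

For $\gamma\notin\Lambda$ there is a unit vector $\eta$ with $\gamma\cdot\eta-W(\eta)\ge\epsilon_1$, where $\epsilon_1>0$ is independent of $\gamma$. Shift the contour in the corresponding Fourier coefficient of $g$ by $i\eta L\log(1/h)$. The contributions of opposite sides cancel up to $\OO(h^\infty)$. Since $L$ is arbitrary, this coefficient is $\OO(h^\infty)$, uniformly in $\gamma$. By a partition of unity, $g$ differs on the real cell by $\OO(h^\infty)$ from a periodic function with uniformly bounded derivatives of each order. The sum of the Fourier terms of that function with $\gamma\notin\Lambda$ is then $\OO(h^\infty)$ as well. Using (\ref{z1}) and (\ref{da}), we obtain
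\begin{equation}\label{four}
Z_N(c)=\sum_{\gamma\in\Lambda}a_\gamma(y)e^{-i\gamma\cdot c/h}+\OO(h^\infty)M_N(y),\qquad\Re c\in Q,\ |\Im c-y|\le h .
\end{equation}
In particular $M_N(y)\le Cm(y)e^{W(y)/h}$, where
$$
m(y)=\max_{\gamma\in\Lambda}|a_\gamma(y)|e^{(\gamma\cdot y-W(y))/h}.
$$

By (\ref{W}), $\gamma\cdot y-W(y)$ is non-increasing along every ray from $y^0$. Integrating (\ref{da}) along such a ray gives
$$
|a_\gamma(y)-a_\gamma(y^0)|\,e^{(\gamma\cdot y-W(y))/h}\le\OO(h^\infty)\sup_{[y^0,y]}m .
$$
Hence $m(y)\le2m(y^0)$. With $a^N=(a_\gamma(y^0))_{\gamma\in\Lambda}$, the formula (\ref{four}) becomes
\begin{equation}\label{final}
Z_N(c)=\sum_{\gamma\in\Lambda}a_\gamma^Ne^{-i\gamma\cdot c/h}+\OO(h^\infty)|a^N|e^{W(\Im c)/h},
\end{equation}
in a fixed neighborhood of $c^0$.

Insert (\ref{final}) in (\ref{z3}), and take Fourier coefficients at $\Im c=y^0$. We get $|a^{N+s}-a^N|=\OO(N^{-\infty})|a^N|$. Since $a^N\ne0$ for large $N$, it follows that $a^N=a+\OO(h^\infty)$ with a constant vector $a\ne0$.

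Finally let $\gamma$ be a vertex of the convex hull of $\Lambda$. The present step can be repeated with $y^0$ replaced by a nearby point, around which $W(y)=\gamma\cdot y$. There it gives $Z_N=(a'+\OO(h^\infty))e^{-i\gamma\cdot c/h}$ with $a'\ne0$. Comparison with (\ref{final}) shows that $a_\gamma=a'\ne0$.

\medskip
It remains to include the lower order terms of $P$. Take $f_0=p-z_0$, and apply Proposition \ref{compare} with $s=0$ and $A(f)=\Op(f)+P-\Op(p)$. We define $f'$ by requiring that it have the same actions $J_j$ as $A(f)$, and the same coordinates $c_{b+1},\dots,c_n$ as $f$. Then we put $f=p-z$ and use (\ref{final}) at $f'$. The factor $e^\kappa$ is absorbed in $e^{S/h}$, and the additive error is negligible because $W>\lambda$. We have proved the following theorem, in which there is no genericity assumption beyond (\ref{nd}).

\begin{theo}\label{det}
Let $P$ satisfy {\rm(\ref{P})} and {\rm(\ref{nd})}, in case {\rm(G)} or {\rm(S)}, and let $z_0$ be a regular value of $p:\X\to\C$. Let $J_\gamma(z;h)=I_\gamma(p-z)+\OO(h)$, $\gamma\in\Gamma$, be the full actions of $P-z$. Then there are a non-empty finite set $\Lambda\subset\Gamma$, constants $a_\gamma,\beta\in\C$, and a holomorphic function $S(z;h)\sim\sum_{j\ge0}h^jS_j(z)$, such that
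\begin{equation}\label{main}
\det(P-z)=N^\beta e^{S(z;h)/h}\Big(\sum_{\gamma\in\Lambda}a_\gamma e^{-iJ_\gamma(z;h)/h}+\OO(h^\infty)\max_{\gamma\in\Lambda}\big|e^{-iJ_\gamma(z;h)/h}\big|\Big),
\end{equation}
uniformly in a fixed neighborhood of $z_0$. We have $a_\gamma\ne0$ at every vertex of the convex hull of $\Lambda$. The set $\Lambda$ and the constants $a_\gamma$ do not depend on $N$, $z$, or $p_1,p_2,\dots$
\end{theo}

\section{Bohr--Sommerfeld conditions and the limit distribution}

The imaginary part of $I_\gamma$ depends only on the class $\gamma\in\Gamma$. By Proposition \ref{per}(b), $\Im I_\gamma$ is locally a submersion on the regular part of $\PP_d$ when $\gamma\ne0$. So is $(\Im I_\gamma,\Im I_{\gamma'})$ when $\gamma$ and $\gamma'$ are independent. Cover the regular part by countably many balls, and apply Sard's theorem to the projections of the zero sets along the constants. Almost every $p\in\PP_d$ then satisfies (\ref{nd}) and has the following two properties, at regular values $z$:
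\begin{itemize}
\item[(1)] If $\gamma\ne0$ and $I_\gamma(p-z)$ is real, then $\partial_zI_\gamma(p-z)\ne0$.
\item[(2)] The points at which two given independent classes both have real action are isolated.
\end{itemize}

Fix such a $p$, a regular value $z_0$, and a point $z_1$ in the neighborhood of Theorem \ref{det}. The $\gamma\in\Lambda$ which maximize $\Im I_\gamma(p-z_1)$ are those in a face of the convex hull of $\Lambda$. Near $z_1$, the other terms of (\ref{main}) are relatively exponentially small. By (2), the face has dimension $0$ or $1$, except at isolated points $z_1$.

If the face is a vertex, $\det(P-z)$ has no zeros near $z_1$ for large $N$. If it is an edge, its lattice points are $\gamma_0+j\gamma$, $0\le j\le m$, and $I_\gamma(p-z_1)$ is real. By (1) we may use $\zeta=J_\gamma(z;h)/h$ as a variable. Up to a non-vanishing factor, the determinant is
$$
\prod_{j=1}^m\big(e^{-i\zeta}-e^{-2\pi i\theta_j}\big)+\OO(h^\infty)\big(1+|e^{-i\zeta}|^m\big).
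$$
The $\theta_j$ are finite complex constants because the two extreme coefficients are nonzero. By Rouch\'e's theorem, the zeros are the points of $2\pi(\Z+\theta_j)$, $1\le j\le m$, with multiplicities and up to $\OO(h^\infty)$.

It also follows that $h\log|\det(P-z)|$ converges almost everywhere, hence in $L^1_{\rm loc}(\C)$, to a subharmonic function $U_p$ which depends only on $p$. Near a regular value,
$$
U_p=\Re S_0+\max_{\gamma\in\Lambda}\Im I_\gamma(p-z).
$$
The normalized eigenvalue counting measures therefore converge to the probability measure $\mu_p=\Delta U_p/4\pi$. Near the regular values it has no atoms and is carried by the arcs that correspond to edges. On such an arc it equals $m|dI_\gamma|/4\pi$.

We must still exclude mass at the finitely many critical values. By (\ref{final}) and Proposition \ref{per}(b), $h\log|D_N|$ converges almost everywhere on $\PP_d$ to a plurisubharmonic function $U$. For almost every $p$ we have $U(p-z)=U_p(z)$. Let $\mathcal D\subset\PP_d$ be the closure of the set of $f$ for which $0$ is a critical value. The pairs $(x,f)$ with $f(x)=0$ and $d(f|_\X)(x)=0$ form a vector bundle over $\X$. Hence $\mathcal D$ is an irreducible proper algebraic subvariety. By Siu's decomposition theorem \cite[Chapter III]{De}, the part of $dd^cU$ carried by $\mathcal D$ vanishes unless $\mathcal D$ is a hypersurface and $U$ has positive Lelong number at every point of it.

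Now $\mathcal D$ contains every non-constant real $f\in\PP_d$ whose minimum on $S^2$ is $0$. For such $f$ the matrix $\Op(f)$ is Hermitian. By (\ref{star}) and (\ref{trace}), its eigenvalue distribution tends to $f_*(\sigma/4\pi)$, which has no atoms. By Hartogs' lemma,
$$
U(f-z)\ge\frac1{2\pi}\int_{S^2}\log|f-z|\,\sigma ,
$$
so the Lelong number of $U$ at $f$ is zero. Thus $dd^cU$ has no mass on $\mathcal D$. By Fubini's theorem, $\mu_p$ has no mass at the critical values for almost every $p$. The outcome of this section is the following theorem.

\begin{theo}\label{BS}
In case {\rm(G)} or {\rm(S)}, for almost every $p\in\PP_d$ there is a closed countable set $\mathcal Z\subset\C$, accumulating at most at the critical values of $p:\X\to\C$, such that the following holds for every $P$ as in {\rm(\ref{P})} with leading symbol $p$.

\smallskip\noindent{\rm(i)} Each $z_1\notin\mathcal Z$ has a neighborhood, independent of $N$, of one of two kinds. In the first, $P$ has no eigenvalues for large $N$. In the second there are a cycle $\gamma$, with $I_\gamma(p-z_1)\in\R$ and $\partial_zI_\gamma(p-z)\ne0$, and constants $\theta_1,\dots,\theta_m\in\C$ depending only on $p$. The eigenvalues of $P$ there are given, with their algebraic multiplicities and modulo $\OO(h^\infty)$, by the solutions $z$ of
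\begin{equation}\label{quant}
J_\gamma(z;h)=2\pi h(l+\theta_j),\qquad l\in\Z,\quad1\le j\le m .
\end{equation}
Here $J_\gamma(z;h)\sim I_\gamma(p-z)+hJ_{\gamma,1}(z)+h^2J_{\gamma,2}(z)+\dots$ is the full action of $P-z$, whose terms are holomorphic.

\smallskip\noindent{\rm(ii)} The normalized eigenvalue counting measures converge weakly to a probability measure $\mu_p$ with $\mu_p(\mathcal Z)=0$. In a neighborhood of the second kind, $\mu_p$ is the measure $m|dI_\gamma|/4\pi$ on the analytic arc $\Im I_\gamma(p-z)=0$.
\end{theo}

\Remark Outside any fixed neighborhood of $\mathcal Z$, finitely many conditions (\ref{quant}) give all the eigenvalues. By (ii), the proportion left out is arbitrarily small for large $N$ if the neighborhood is small. Near a point of $\mathcal Z$ which is not a critical value, the eigenvalues are still the zeros of the expression (\ref{main}).

\section{Complex potentials on the 2-sphere}

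Let $V$ be a complex polynomial of degree $\le d'$ on $S^2$. Let $\Pi_k$ be the projection onto the spherical harmonics of degree $k$, which form $\HH_N$ with $N=2k+1$. Thus $h=(k+1/2)^{-1}$. For $\|V\|_\infty\le k/10$, let $\Pi^V$ be the Riesz projection of $-\Delta+V$ for the disc of radius $k$ around $k(k+1)$. The operator $T=\Pi_k\Pi^V\Pi_k$ on $\HH_N$ satisfies $\|T-1\|<1/2$. The map $\Pi^VT^{-1/2}$ sends $\HH_N$ onto the range of $\Pi^V$, with inverse $T^{-1/2}\Pi_k$. The eigenvalues in the cluster are therefore exactly $k(k+1)+z$, where $z$ is an eigenvalue of
$$
P=T^{-1/2}\Pi_k\big(-\Delta+V-k(k+1)\big)\Pi^VT^{-1/2}=T^{-1/2}\Pi_kV\Pi^VT^{-1/2}.
$$
The first expression shows that $P$ is symmetric for the bilinear form $\int uv$.

We verify (\ref{P}). The matrix $P$ is holomorphic in $V$ and is $\OO(k)$ for $\|V\|_\infty\le k/10$. Its homogeneous Taylor term $P^{(j)}$ of degree $j\ge1$ thus has norm $\le Ck(10\|V\|_\infty/k)^j$. By equivariance under rotations, $P^{(j)}$ has components only in the degrees $\le jd'$. For fixed $V$ and every $R$, it follows that
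$$
\sum_{j>\nu}|P^{(j)}|_R=\OO(h^\nu).
$$

It suffices now to show that each $P^{(j)}$ is a polynomial in the $L_i$ with coefficients rational in $k$. The norm bound then gives it an expansion in powers of $h$, starting with $h^{j-1}$. By the perturbation series, $P^{(j)}$ is a finite sum of products $\Pi_kV\Pi_{k+m_1}V\cdots V\Pi_k$, with bounded $m_i$ and rational coefficients. Write $x_i=x_i^++x_i^-$, where $x_i^\pm$ changes the degree of a spherical harmonic by $\pm1$. On harmonic polynomials of degree $k$ we have $x_i^-=\partial_i/(2k+1)$.

The matrix $(x_i^\mp x_l^\pm)_{i,l}$ is an invariant operator on $\HH_N\otimes\C^3$ which factors through $\HH_{N\pm2}$. It is a multiple of the projection onto that component. The multiple is rational in $k$, since
$$
\sum_ix_i^+x_i^-=\frac k{2k+1},\qquad\sum_ix_i^-x_i^+=\frac{k+1}{2k+1}.
$$
As in section 4, the projection is a polynomial in the $L_i$ with rational coefficients. Now every non-empty word in the $x_i^\pm$ which preserves the degree contains an adjacent pair with opposite signs. We replace that pair by a polynomial in the $L_i$, and commute this polynomial to the left, using $[L_1,x_2^\pm]=ix_3^\pm$ and the similar relations. Induction on the length of the word proves (\ref{P}), and we are in case (S).

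The leading symbol comes from $P^{(1)}=\Pi_kV\Pi_k$. For $V$ harmonic of degree $\ell$, this is a multiple of $\Op(V)$, by Schur's lemma. Testing the zonal harmonic on $(x_1+ix_2)^k$ shows that the multiple tends to the value at $0$ of the Legendre polynomial of degree $\ell$. That value is the eigenvalue of the great circle average, and it is nonzero precisely for even $\ell$. Hence $p=\langle V\rangle$, where $\langle V\rangle(x)$ is the mean of $V$ over the great circle orthogonal to $x$. Moreover, $V\mapsto\langle V\rangle$ is a linear map onto the even polynomials of degree $\le d'$. Theorems \ref{det} and \ref{BS} now give our final result.

\begin{theo}\label{sphere}
Let $d'\ge2$. For almost every complex polynomial $V$ of degree $\le d'$ on $S^2$, write the eigenvalues of $-\Delta+V$ in the $k$-th cluster as $k(k+1)+z$, and put $h=(k+1/2)^{-1}$. Then the numbers $z$ satisfy conclusions {\rm(i)} and {\rm(ii)} of Theorem {\rm\ref{BS}}, with $p=\langle V\rangle$. Near every regular value of $\langle V\rangle$, the characteristic polynomial of the cluster has the expansion {\rm(\ref{main})}.

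In particular, away from a countable set the numbers $z$ are given to all orders by the Bohr--Sommerfeld conditions {\rm(\ref{quant})}, along cycles in the complex curves $\langle V\rangle=z$. Their distribution converges to a probability measure carried by analytic arcs.
\end{theo}

\Remark By (\ref{trace}), the limit measure has the same holomorphic moments as Weinstein's measure $\langle V\rangle_*(\sigma/4\pi)$. For almost every complex $V$ the latter is absolutely continuous in the plane, so the two are mutually singular.

\Remark The reduction also applies when the first average vanishes, as in \cite{HiSj2}. Let $q$ be any odd complex polynomial of degree $\le d'$, let $\deg r\le2d'$, and take $V=iq+h^2r$ in the $k$-th cluster. Then
$$
h^2(-\Delta+V)=-h^2\Delta+i\epsilon q+\epsilon^2r,\qquad\epsilon=h^2 .
$$
The Taylor terms of degree $1$ and $3$ in $q$ alone vanish by parity. In the term of degree $2$, the contributions of $\Pi_{k+m}$ and $\Pi_{k-m}$ cancel to leading order, because the $x_i^\pm$ commute modulo $\OO(h)$. Hence $h^{-2}P$ satisfies (\ref{P}), with leading symbol $\langle r\rangle+p_q$, where $p_q$ is an even polynomial of degree $\le2d'$ depending only on $q$. For every $q$ and almost every $r$, Theorem \ref{BS} thus applies to the numbers $z/h^2$, with no relation between the real and imaginary parts of this second average.

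\begin{thebibliography}{99}
\bibitem{Av} A. Avila, {\it Global theory of one-frequency Schr\"odinger operators}, Acta Math. 215 (2015).
\bibitem{Az} V. Azarin, {\it Growth theory of subharmonic functions}, Birkh\"auser, 2009.
\bibitem{BoUr} D. Borthwick and A. Uribe, {\it On the pseudospectra of Berezin--Toeplitz operators}, Methods Appl. Anal. 10 (2003).
\bibitem{CdV} Y. Colin de Verdi\`ere, {\it Singular Lagrangian manifolds and semiclassical analysis}, Duke Math. J. 116 (2003).
\bibitem{DeLF} A. Deleporte and Y. Le Floch, {\it Regular Bohr--Sommerfeld rules for non-self-adjoint Berezin--Toeplitz operators and complex Lagrangian states}, arXiv:2504.00965.
\bibitem{De} J.-P. Demailly, {\it Complex analytic and differential geometry}, online book, 2012.
\bibitem{GMN} D. Gaiotto, G. Moore and A. Neitzke, {\it Spectral networks}, Ann. Henri Poincar\'e 14 (2013).
\bibitem{Gr} H. Grauert, {\it Holomorphe Funktionen mit Werten in komplexen Lieschen Gruppen}, Math. Ann. 133 (1957).
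\bibitem{Gu} V. Guillemin, {\it Some spectral results for the Laplace operator with potential on the $n$-sphere}, Adv. Math. 27 (1978).
\bibitem{GuUr} V. Guillemin and A. Uribe, {\it Spectral properties of a certain class of complex potentials}, Trans. Amer. Math. Soc. 279 (1983).
\bibitem{Gutt} S. Gutt, {\it An explicit $*$-product on the cotangent bundle of a Lie group}, Lett. Math. Phys. 7 (1983).
\bibitem{HiSj1} M. Hitrik and J. Sj\"ostrand, {\it Non-selfadjoint perturbations of selfadjoint operators in 2 dimensions I}, Ann. Henri Poincar\'e 5 (2004).
\bibitem{HiSj2} M. Hitrik and J. Sj\"ostrand, {\it Non-selfadjoint perturbations of selfadjoint operators in 2 dimensions II. Vanishing averages}, Comm. Partial Differential Equations 30 (2005).
\bibitem{HiSj3} M. Hitrik and J. Sj\"ostrand, {\it Non-selfadjoint perturbations of selfadjoint operators in two dimensions IIIa. One branching point}, Canad. J. Math. 60 (2008).
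\bibitem{Ho} L. H\"ormander, {\it The analysis of linear partial differential operators I}, Springer, 1983.
\bibitem{MeSj1} A. Melin and J. Sj\"ostrand, {\it Determinants of pseudodifferential operators and complex deformations of phase space}, Methods Appl. Anal. 9 (2002).
\bibitem{MeSj2} A. Melin and J. Sj\"ostrand, {\it Bohr--Sommerfeld quantization condition for non-selfadjoint operators in dimension 2}, Ast\'erisque 284 (2003).
\bibitem{Re} N. Reguer, {\it Eigenvalues of non self-adjoint Toeplitz operators near an elliptic critical value with analytic regularity}, arXiv:2603.15090.
\bibitem{Ro} O. Rouby, {\it Bohr--Sommerfeld quantization conditions for non-selfadjoint perturbations of selfadjoint operators in dimension one}, Int. Math. Res. Not. (2018).
\bibitem{Sh1} B. Shapiro, {\it The enigma of locally Toeplitz matrices. I. Discrete Schr\"odinger operators with complex potential}, arXiv:2611.09301.
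\bibitem{Sh2} B. Shapiro, {\it Van Vleck spectra of high-order Heun operators: finite-band universality and exterior asymptotics}, arXiv:2607.02700.
\bibitem{STT} B. Shapiro, K. Takemura and M. Tater, {\it On spectral polynomials of the Heun equation. II}, arXiv:0904.0650.
\bibitem{Vo} A. Voros, {\it The return of the quartic oscillator. The complex WKB method}, Ann. Inst. H. Poincar\'e A 39 (1983).
\bibitem{We} A. Weinstein, {\it Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. 44 (1977).
\end{thebibliography}

\end{document}
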